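\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\RPf}{\R_{\mathrm{Pfaff}}}
\newcommand{\Ralg}{\R_{\mathrm{alg}}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\dist}{dist}

\title{Pfaffian closures of sharply o-minimal structures}
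\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Pfaffian closure of every sharply o-minimal structure is
sharply o-minimal, with sharp cell decomposition. In particular this holds for
the structure generated by the unrestricted Pfaffian functions. For this
structure, and for the whole Pfaffian closure of the real field, we prove the
sharp form of Wilkie's conjecture. This extends results of
Binyamini--Carmon--Novikov on the exponential function. The main tool is a
theorem of the complement for Hausdorff limits, in which formats do not depend
on degrees.

We also show that the sharp form of Wilkie's conjecture fails in some sharply
o-minimal structures.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background and main results}

\subsubsection{Sharp o-minimality and Pfaffian functions}
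In a sharply o-minimal structure \cite{BN,BNZ1}, each definable set has a
\emph{format} $F$ and a \emph{degree} $D$, and the finiteness statements of
o-minimality hold with bounds that are polynomial in $D$ for fixed $F$.
Binyamini and Vorobjov \cite{BV} obtained such bounds for restricted Pfaffian
functions. Binyamini, Carmon and Novikov \cite{BCN} recently treated the
unrestricted exponential. They proved that $\cS(\exp)$ is sharply o-minimal
when $\cS$ is an \emph{analytically generated} sharply o-minimal structure
that has sharp cell decomposition and contains $\exp|_{[0,1]}$. Their proof
uses a preparation theorem that is special to $\exp$.

Let $\RPf$ be generated by all Pfaffian functions on products of open
intervals, bounded or not. It is a reduct of $\cP(\Ralg)$, where $\Ralg$ is the
real field and the \emph{Pfaffian closure} $\cP(\cS)$ is obtained from $\cS$ by
repeatedly adjoining Rolle leaves (see Section~\ref{sec:rolle}). The
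o-minimality of these structures is due to Wilkie \cite{Wil} and Speissegger
\cite{Spe}. Effective bounds are known \cite{BS,FS,Bin}, but sharp
o-minimality of $\RPf$ has remained a conjecture; see for instance
\cite[Appendix A.2]{Cost}.

\begin{main}\label{thm:A}
If $\cS$ is sharply o-minimal, then $\cP(\cS)$ and $\cS(\exp)$ are sharply
o-minimal, with sharp cell decomposition. So is $\RPf$. In $\RPf$ and in
$\cP(\Ralg)$, a Pfaffian function in $n$ variables, with a chain of length $r$
and all degrees at most $D$, has format $O_{n,r}(1)$ and degree
$\poly_{n,r}(D)$.
\end{main}

Thus the sharp o-minimality theorem of \cite{BCN} needs no analytic hypothesis
on $\cS$, and $\exp$ may be replaced by all Rolle leaves. Theorem~\ref{thm:A}
also confirms the expectation in \cite{Bin} that sharp o-minimality of the
log-Noetherian structure would imply that of its Pfaffian extension.

\subsubsection{Wilkie's conjecture}
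Given $X\subset\R^n$, remove all connected semialgebraic subsets of positive
dimension to obtain $X^{\mathrm{trans}}$. Let $X(g,H)$ consist of the $x\in X$
with $[\mathbb Q(x):\mathbb Q]\le g$ whose coordinates have multiplicative
height at most $H$. Wilkie conjectured \cite{PW} that
$\#X^{\mathrm{trans}}(1,H)$ is polylogarithmic in $H$ for $X$ definable in
$\R_{\exp}$. Binyamini, Novikov and Zak \cite{BNZ2} proved this, and for
restricted Pfaffian functions they proved the sharp form
\begin{equation}\label{eq:wilkie}
 \#X^{\mathrm{trans}}(g,H)\le\poly_F(D,g,\log H)
 \quad\text{for all $X$ of format $F$ and degree $D$.}
\end{equation}
In \cite{BCN} the bound \eqref{eq:wilkie} is proved for the structures
$\cS(\exp)$ above, such as $\R(\exp,\sin|_{[0,1]})$. For $\RPf$ an effective
bound of order $H^\eps$ is given in \cite{BJST}.

\begin{main}\label{thm:B}
The bound \eqref{eq:wilkie} holds in $\cP(\Ralg)$, and hence in $\RPf$, for
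the filtration of Theorem~\ref{thm:A}.
\end{main}

In view of Theorem~\ref{thm:A}, one would like to have \eqref{eq:wilkie} in
every sharply o-minimal structure. This is false.

\begin{main}\label{thm:C}
There is a sharply o-minimal filtration on $\R_{\exp}$, with sharp cell
decomposition, for which \eqref{eq:wilkie} fails. It fails already for
rational points on plane curves.
\end{main}

By the main theorem of \cite{BNZ2}, this filtration does not have sharp
derivatives. This answers the question in \cite[Remark 9]{BNZ2}. The
counterexample is a sequence of curves of growing degree. We do not know
whether a single set in a sharply o-minimal structure can violate the weaker
bound $\poly_X(g,\log H)$.

\subsubsection{Hausdorff limits and complements}
The use of limits to prove theorems of the complement goes back to Charbonnel
\cite{Cha}, Wilkie \cite{Wil}, Lion--Rolin \cite{LR} and Speissegger
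\cite{Spe}; see \cite{Gab,Zell} for quantitative results. The difficulty in
making such a theorem sharp is that describing a fiber with $N$ points takes
$N$ variables, so that the format comes to depend on the degree.

We approximate compact sets by open sets. We do not describe these open sets,
and only require that their boundaries lie in null sets of small complexity.
Complements then cost nothing. When an open set is projected, each boundary
point of the image lies under a collision of two points of the old null set.
Two variables suffice to detect a collision, however large the fibers are.

This method does not give the description of definable functions by terms that
is obtained for $\cS(\exp)$ in \cite{BCN}.

\subsection{Full statements}
The notions concerning filtrations are recalled in
Section~\ref{sec:previous}.

\begin{theorem}\label{thm:closure}
Every sharply o-minimal structure $(\cS,\Omega)$ has a sharply o-minimal
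expansion $(\cS^\infty,\Omega^\infty)$ in which the following have format
$O_F(1)$ and degree $\poly_F(D)$:
\begin{enumerate}
\item the sets in $\Omega_{F,D}$;
\item the Rolle leaves of $1$-forms in $\Omega^\infty_{F,D}$;
\item the Hausdorff limits of sequences of bounded sets in
$\Omega^\infty_{F,D}$.
\end{enumerate}
Every structure between $\Ralg$ and $\cS^\infty$, with the induced filtration,
is sharply o-minimal and has sharp cell decomposition.
\end{theorem}

For a definable function $g$ and vector field $\xi$ on $\R^n$, put
$\xi g=\sum_i\xi_i\partial_ig$. The iterates $\xi^rg$ are defined almost
everywhere. We say that $(\cS,\Omega)$ has \emph{sharp Lie derivatives} if,
for $g,\xi\in\Omega_{F,D}$, the function $\xi^rg$ agrees almost everywhere
with a function of format $O_F(1)$ and degree $\poly_F(D,r)$.

\begin{theorem}\label{thm:count}
Suppose that $(\cS,\Omega)$ is sharply o-minimal, with sharp cell
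decomposition and sharp Lie derivatives. Then $(\cS^\infty,\Omega^\infty)$ has
sharp Lie derivatives and sharp derivatives, and satisfies \eqref{eq:wilkie}.
The hypothesis holds for $\Ralg$ with its usual filtration.
\end{theorem}

We do not know whether analytic generation, the hypothesis of the general
counting theorem in \cite{BCN}, implies sharp Lie derivatives.

Our theorem of the complement also gives a criterion for sharp o-minimality.
Let $f_i:\R^{n_i}\to\R$, $i\in I$, be continuous functions, each assigned a
pair of positive integers $(F_i,D_i)$ with $F_i\ge n_i$. An
\emph{$(F,D)$-term} is a function
\[
 P\bigl(x,f_{i_1}(x^{(1)}),\dots,f_{i_k}(x^{(k)})\bigr),\qquad x\in\R^n,
\]
where $P$ is a polynomial, the $x^{(j)}$ are disjoint subtuples of $x$, and
$n,k,F_{i_j}\le F$ and $\deg P,D_{i_j}\le D$.

\begin{theorem}\label{thm:criterion}
The following are equivalent.
\begin{enumerate}
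\item The zero set of each $(F,D)$-term has at most $\poly_F(D)$ connected
components.
\item The expansion of the real field by the $f_i$ has a sharply o-minimal
filtration with sharp cell decomposition, in which $f_i$ has format
$O_{F_i}(1)$ and degree $\poly_{F_i}(D_i)$.
\end{enumerate}
\end{theorem}

This is a sharp analogue of the o-minimality tests of \cite{Wil,KM}. It
assumes neither smoothness nor o-minimality.

\subsection{Structure of the paper}
Section~\ref{sec:filtrations} contains preliminaries on filtrations and
limits. In Section~\ref{sec:complement} we prove the theorem of the complement
and Theorem~\ref{thm:criterion}. In Section~\ref{sec:rolle} we prove
Theorems~\ref{thm:closure} and~\ref{thm:A}. Theorems~\ref{thm:count}
and~\ref{thm:B} are proved in Section~\ref{sec:count}. The proof of
Theorem~\ref{thm:C}, in Section~\ref{sec:example}, does not use
Section~\ref{sec:count}.

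\subsection{Notation}
We write $O_a(1)$ for a constant depending only on $a$, and $\poly_a(b)$ for a
polynomial in $b$ depending only on $a$. These may also depend on the fixed
filtration under discussion. They never depend on real parameters such as
$\eps$ or the size of a box.

Boxes are bounded. For $A\subset\R^n$, we write $\partial A$ for the
topological boundary, $A_x$ for a fiber, and
$A^\eps=A+(-\eps,\eps)^n$. Lebesgue measure is denoted by $\mu$, and
\emph{null} means of measure zero. Components are connected components. Maps
and forms are identified with their graphs. We use basic o-minimal geometry
\cite{vdD} freely.

A \emph{filtered class} $\cA$ consists of families $\cA_{F,D}$, $F,D\ge1$, of
subsets of the spaces $\R^n$, $n\le F$, increasing in both indices. The
members of $\cA_{F,D}$ have \emph{complexity} $(F,D)$. When the data of a
statement have complexity $(F,D)$, we call a set \emph{controlled} if it has
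complexity $(O_F(1),\poly_F(D))$. A class is \emph{sharply closed} under an
operation if the result is always controlled. For a finite union, $D$ is here
the sum of the degrees. The \emph{positive operations} are finite unions,
intersections and products of two sets, and images under surjective linear
maps.

\section{Filtrations and Hausdorff limits}\label{sec:filtrations}

In this section we put the axioms of sharp o-minimality in a form that is easy
to verify, and record the basic properties of limits.

\subsection{Previous work}\label{sec:previous}
A \emph{filtration} on an expansion $\cS$ of the real field is a filtered
class $\Omega$ whose members are exactly the definable sets. It is
\emph{sharply o-minimal} \cite{BNZ1} if the following hold. The zero set of a
polynomial of degree $D$ in $F$ variables is in $\Omega_{F,D}$. Complements
and coordinate projections preserve complexity, and a product with $\R$ raises
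the format by one. Finite unions and intersections preserve the format and add
the degrees. Finally, subsets of $\R$ in $\Omega_{F,D}$ have at most
$\poly_F(D)$ components. In a \emph{weakly sharp} filtration, complements,
projections and finite intersections may raise the format by one.

\emph{Sharp cell decomposition} means that any $k$ subsets of $\R^n$ in
$\Omega_{F,D}$ admit a compatible cylindrical decomposition into
$\poly_F(D,k)$ controlled cells. It yields controlled definable choice
\cite[Section 2.3]{BNZ2}. \emph{Sharp derivatives} means that for
$f\in\Omega_{F,D}$ the derivative $\partial^\alpha f$, on the open set where
$f$ is $C^{|\alpha|}$, has complexity $(O_F(1),\poly_F(D,|\alpha|))$. We write
$\Omega\le\Omega'$ if the sets in $\Omega_{F,D}$ are controlled in $\Omega'$.
If also $\Omega'\le\Omega$, the filtrations are \emph{equivalent}.

\begin{theorem}[Binyamini--Novikov--Zak]\label{thm:BNZ}\leavevmode
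\begin{enumerate}
\item In a weakly sharp filtration, every set of complexity $(F,D)$ has at
most $\poly_F(D)$ components \cite[Proposition 1.14]{BNZ1}.
\item If $\Omega$ is sharply o-minimal, then $\Omega\le\Omega'$ for a sharply
o-minimal filtration $\Omega'$ on the same structure that has sharp cell
decomposition \cite[Theorem 1.16]{BNZ1}.
\item A weakly sharp filtration with sharp cell decomposition is equivalent to
a sharply o-minimal one \cite[Proposition 1.18]{BNZ1}.
\item A sharply o-minimal structure with sharp cell decomposition and sharp
derivatives satisfies \eqref{eq:wilkie} \cite[Theorem 1]{BNZ2}.
\end{enumerate}
\end{theorem}

\subsection{Regular filtrations}

\begin{definition}
A \emph{Khovanskii class} is a filtered class such that:
\begin{enumerate}
\item[(K1)] zero sets of polynomials of degree at most $D$ in at most $F$
variables are controlled;
\item[(K2)] it is sharply closed under the positive operations;
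\item[(K3)] its subsets of $\R$ of complexity $(F,D)$ have at most
$\poly_F(D)$ components.
\end{enumerate}
A \emph{regular filtration} is a Khovanskii class that is also sharply closed
under taking complements and components.
\end{definition}

Open and closed half-spaces are projections of quadrics. So in a Khovanskii
class the complexity of a polyhedron is bounded in terms of the dimension and
the number of inequalities. The sets of a regular filtration form an o-minimal
structure, and a formula of length $O_F(1)$ in controlled sets defines a
controlled set. Regularity passes to reducts that expand the real field,
because components of definable sets are definable in any o-minimal structure
on $\R$. A sharply o-minimal filtration with sharp cell decomposition is
regular. The converse uses an idea of \cite{BV,BNZ1}.

\begin{lemma}\label{lem:regular}
A regular filtration $\Omega$ has sharp cell decomposition and is equivalent
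to a sharply o-minimal filtration.
\end{lemma}

\begin{proof}
Let $\Omega'_{F,D}$ consist of the unions $\bigcup A_i\subset\R^n$, $n\le F$,
with $A_i\in\Omega_{a(F),p_F(D_i)}$ and $\sum D_i\le D$. Choose the numbers
$a(F)$ and the polynomials $p_F$ recursively, each sufficiently large. A
finite intersection is the complement of a union of complements, so $\Omega'$
is weakly sharp. It is equivalent to $\Omega$. By Theorem~\ref{thm:BNZ}(1),
controlled sets have $\poly_F(D)$ components. By Theorem~\ref{thm:BNZ}(3), it
remains to prove sharp cell decomposition. We use induction on the ambient
dimension, the case of $\R$ being clear.

Let $X_1,\dots,X_k\subset\R^{n+1}$ be in $\Omega_{F,D}$, and put
$B_i=\{(x,y):y\in\partial((X_i)_x)\}$. Fix $i$. For controlled
$T\subset\R^n$, let $T^*$ consist of the points having a neighborhood in $T$
on which the finite set $(B_i)_x$ varies continuously in the Hausdorff metric
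and has gaps bounded away from zero. This set is controlled. Ordinary cell
decomposition gives $\dim(T\setminus T^*)<\dim T$. Over a component of $T^*$,
the components of $B_i$ are graphs of continuous functions. Start from
$T=\R^n$ and repeat with $T\setminus T^*$. After at most $n+1$ steps, $B_i$ is
written as a union of $\poly_F(D)$ controlled graphs of continuous functions.

Let $f,f'$ range over these functions, for all $i$. Apply the induction
hypothesis to their domains, to the sets $\{f<f'\}$ and $\{f=f'\}$, to the
projections of the $X_i$, and to the sets
\[
 \{x:(x,f(x)+\sigma t)\in X_i\text{ for all small }t>0\},
 \qquad \sigma\in\{-1,0,1\}.
\]
Over each resulting cell, the graphs and the bands that they bound are the
required cells.
\end{proof}

\subsection{Limits}
Bounded sets $A_j\subset\R^n$ \emph{converge} to a compact set $X$ if, for
each $\eps>0$, we have $A_j\subset X^\eps$ and $X\subset A_j^\eps$ for large
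$j$. Every uniformly bounded sequence has a convergent subsequence. For a
filtered class $\cA$, let $(\lim\cA)_{F,D}$ consist of the limits of sequences
of bounded sets in $\cA_{F,D}$. The sequences are arbitrary, and need not lie
in a definable family. Part (c) below is a standard type of tube estimate;
compare \cite{YC}.

\begin{lemma}\label{lem:limits}
Suppose that $\cA$ satisfies \textup{(K2)} and \textup{(K3)}, and that open
boxes in $\R^n$ have complexity $(O_n(1),O_n(1))$ in $\cA$. Put
$\cB=\lim\cA$, and let $X\in\cB_{F,D}$.
\begin{enumerate}
\item[(a)] $\cB_{F,D}$ is closed under limits, and $X$ has a basis of open
neighborhoods that are controlled in $\cA$.
\item[(b)] $\cB$ satisfies \textup{(K2)} and \textup{(K3)}.
\item[(c)] If $X\subset[-R,R]^n$ and $0<\eps\le1\le R$, then
$\mu(X^\eps\setminus X)\le\poly_F(D)R^{n-1}\eps$.
\item[(d)] If $X_j\in\cB_{F,D}$ and $X_j\to X$, then
$\mu(X_j\setminus X)+\mu(X\setminus X_j)\to0$.
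\end{enumerate}
\end{lemma}

\begin{proof}
(a) The first claim is a diagonal argument. For the second, choose
$A\in\cA_{F,D}$ with $X\subset A^\eps\subset X^{2\eps}$. The set $A^\eps$ is a
linear image of the product of $A$ with a box, so it is controlled.

(b) Unions, products and linear images commute with limits. Given also
$Y\in\cB_{F,D}$, intersect the neighborhoods of $X$ and $Y$ from (a). The
result lies between $X\cap Y$ and $X^{2\eps}\cap Y^{2\eps}$, so by compactness
it tends to $X\cap Y$ as $\eps\to0$. If $X$ has at least $m$ components, it is
a disjoint union of $m$ nonempty compact sets. Every set close enough to $X$
then has at least $m$ components. This gives (K3).

(c) Put $Y_0=X$ and $Y_i=Y_{i-1}+[-\eps,\eps]e_i$. Segments parallel to the
axes are limits of boxes. By (b), each $Y_{i-1}$ is controlled, and it meets
each line parallel to $e_i$ in at most $\poly_F(D)$ intervals. Fubini's
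theorem bounds $\mu(Y_i\setminus Y_{i-1})$ as required, and
$X^\eps\subset Y_n$.

(d) Apply (c) to $X$ and to $X_j$.
\end{proof}

\section{The theorem of the complement}\label{sec:complement}

In this section we fix a Khovanskii class $\cW$ and construct from it a
regular filtration $\Sigma=\Sigma(\cW)$.

\begin{definition}
Put $\cE=\lim\cW$. Let $\cG_{F,D}$ consist of the bounded open sets whose
boundary is contained in a null set belonging to $\cE_{F,D}$. Put
$\cL=\lim\cG$. Finally, let $\Sigma_{F,D}$ consist of the sets $P$ such that
every finite subset of $P$ is contained in some $X\in\cL_{F,D}$ with
$X\subset P$.
\end{definition}

\subsection{Collisions}
For compact $Z\subset\R^n\times\R$, let $\Delta(Z)$ be the set of $x$ for
which there are $(x_j,y_j),(x_j,y_j')\in Z$ with $x_j\to x$ and
$0<y_j'-y_j\to0$. A set of this kind occurs in the cell decomposition argument
of \cite{Wil}.

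\begin{lemma}\label{lem:collision}
If $Z\in\cE_{F,D}$ is null, then $\Delta(Z)$ is null and controlled in $\cE$.
\end{lemma}

\begin{proof}
For $0<a<b$, the set
\[
 C_{a,b}=\{x:\ a\le y'-y\le b\text{ for some }y,y'\in Z_x\}
\]
is a projection of the intersection of $Z\times Z$ with a compact polyhedron.
So it is controlled in $\cE$. As $a\to0$ it converges to the closure $C_b$ of
$U_b=\bigcup_aC_{a,b}$. As $b\to0$, the sets $C_b$ decrease to $\Delta(Z)$.
Hence $\Delta(Z)$ is controlled.

Lemma~\ref{lem:limits}(d) gives $\mu(C_b)=\mu(U_b)$, so
$\mu(\Delta(Z))=\mu(\bigcap_bU_b)$. If $x\in\bigcap_bU_b$, then $Z_x$ is
infinite. But almost every $Z_x$ is null and has finitely many components, and
is therefore finite.
\end{proof}

\begin{lemma}\label{lem:G}
The class $\cG$ satisfies the hypotheses of Lemma~\ref{lem:limits}. It is also
sharply closed under $(O,O')\mapsto O\setminus\overline{O'}$.
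\end{lemma}

\begin{proof}
The boundary of a finite union, of an intersection, or of
$O\setminus\overline{O'}$ lies in the union of the given boundaries. If
$\partial O\subset Z$ and $\partial O'\subset Z'$, then
$\partial(O\times O')\subset(Z\times Q')\cup(Q\times Z')$ for large closed
boxes $Q,Q'$. Boxes and linear isomorphisms present no difficulty. A null
subset of $\R$ in $\cE_{F,D}$ has at most $\poly_F(D)$ points, which gives
(K3).

It remains to treat the projection $\pi:\R^{n+1}\to\R^n$. By
Lemma~\ref{lem:collision}, it is enough to prove, for bounded open $O$, that
\[
 \partial O\subset Z\quad\Longrightarrow\quad\partial\pi(O)\subset\Delta(Z).
\]
Let $x\in\partial\pi(O)$, so that $x\notin\pi(O)$. Take $x_j\in\pi(O)$ tending
to $x$, and a component $(a_j,b_j)$ of $O_{x_j}$. Both endpoints lie in
$Z_{x_j}$. We may assume that $a_j\to a$ and $b_j\to b$. If $a=b$, then
$x\in\Delta(Z)$. If $a<b$, then
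$\{x\}\times(a,b)\subset\overline O\setminus O\subset Z$, and again
$x\in\Delta(Z)$.
\end{proof}

\subsection{Complements}
Lemma~\ref{lem:limits} now applies to $\cL$. It follows from the definition of
$\Sigma$ that $\Sigma$ satisfies (K2) and (K3), that
$\cL_{F,D}\subset\Sigma_{F,D}$, and that $\Sigma_{F,D}$ is closed under
increasing unions.

\begin{lemma}\label{lem:sigma}\leavevmode
\begin{enumerate}
\item[(a)] If $P\in\Sigma_{F,D}$ is bounded, there are $X_j\in\cL_{F,D}$ with
$X_j\subset P$ and $\overline P\subset X_j^{\eps_j}$, where $\eps_j=2^{-j}$.
Moreover $\overline P\in\cL_{F,D}$, and $\overline P\setminus P$ is null.
\item[(b)] If $X,Y\in\cL_{F,D}$, then $X\setminus Y$ is controlled in
$\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Choose $X_j$ containing a sufficiently dense finite subset of $P$, and
apply Lemma~\ref{lem:limits}(a) and~(d).

(b) Let $N\subset X\setminus Y$ be finite. Choose $O\supset Y$, controlled in
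$\cG$, whose closure misses $N$, and an open box $Q\supset X$. The set
$X\cap\overline{Q\setminus\overline O}$ is controlled in $\cL$, contains $N$
and misses $Y$.
\end{proof}

The next proof compares limits on almost all fibers, as is done for the
$T^\infty$-sets of \cite{LR,Spe}.

\begin{proposition}\label{prop:complement}
$\Sigma$ is sharply closed under complements.
\end{proposition}

\begin{proof}
Let $P\subset\R^n$ be in $\Sigma_{F,D}$. Call a compact set $E\subset\R^n$
\emph{$k$-thin} if all its coordinate projections to $\R^{k+1}$ are null. For
$k=n$ this is no condition. We prove by induction on $k$ that $E\setminus P$
is controlled in $\Sigma$ whenever $E$ is $k$-thin and controlled in $\cL$.
Taking $E=[-R,R]^n$ and the increasing union over $R$ then finishes the proof.

Put $E'=\overline{E\cap P}$. By Lemma~\ref{lem:sigma}, $E'$ is controlled in
$\cL$ and $E\setminus E'$ is controlled in $\Sigma$. If $k=0$, then $E$ is
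finite and $E\setminus P=E\setminus E'$.

Let $k\ge1$. Take $X_j\subset E\cap P$ as in Lemma~\ref{lem:sigma}(a). The
sets $Y_j=\overline{E'\setminus X_j}$ are controlled in $\cL$. A subsequence
converges to a set $E''\subset E'$, which is controlled in $\cL$ and contains
$E'\setminus P$. Thus
\[
 E\setminus P=(E\setminus E')\cup(E''\setminus P),
\]
and it suffices to show that $E''$ is $(k-1)$-thin.

Fix a coordinate projection $\pi$ to $\R^k$. For almost every $x$, the fiber
$E'\cap\pi^{-1}(x)$ is finite. Indeed, its projection to each remaining axis
is null and has finitely many components. Consider closed rational boxes
$B,B'$ with $B$ in the interior of $B'$. For large $j$,
\[
 \pi(E'\cap B)\subset\pi(X_j\cap B')^{\eps_j}.
\]
By Lemma~\ref{lem:limits}(c), the measure of
$\pi(E'\cap B)\setminus\pi(X_j\cap B')$ is $O(2^{-j})$. By the Borel--Cantelli
lemma, almost every $x$ has the following property for all pairs $(B,B')$: if
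$x\in\pi(E'\cap B)$, then $x\in\pi(X_j\cap B')$ for all large $j$. Apply this
to boxes that isolate the points of a finite fiber. We find that, for almost
every $x$, the fiber $E'\cap\pi^{-1}(x)$ lies in $X_j$ for all large $j$.

Hence $\mu(\pi(E'\setminus X_j))\to0$. By Lemma~\ref{lem:sigma}(a), the
closure $\pi(Y_j)$ of this set has the same measure. Lemma~\ref{lem:limits}(d)
now gives $\mu(\pi(E''))=0$.
\end{proof}

\begin{theorem}\label{thm:sigma}
$\Sigma(\cW)$ is a regular filtration, with the following properties.
\begin{enumerate}
\item[(a)] A continuous $f:\R^n\to\R$ in $\cW_{F,D}$ is controlled in
$\Sigma$.
\item[(b)] A limit of bounded sets in $\Sigma_{F,D}$ is in $\Sigma_{F,D}$.
\item[(c)] A bounded null set $P\in\Sigma_{F,D}$ is contained in a null set
that is controlled in $\cE$.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) Let $Q$ be an open box. The boundary of
$\{(x,y):x\in Q,\ |y-f(x)|<\eps\}$ lies in the union of the boundary of a box
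and two translates of the graph of $f|_{\overline Q}$. So this set is
controlled in $\cG$. Letting $\eps\to0$, we see that $f|_{\overline Q}$ is
controlled in $\cL$, and (a) follows. Applied to polynomials, (a) gives (K1).
By Proposition~\ref{prop:complement}, the sets in $\Sigma$ therefore form an
o-minimal expansion of the real field.

Let $C$ be a component of $P\in\Sigma_{F,D}$, and let $X\subset P$ be the
limit of sets $O_j\in\cG_{F,D}$. By o-minimality $X$ has finitely many
components, so $Y=X\cap C$ and $X\setminus Y$ are compact. For small $\delta$
and large $j$, the set $O_j\cap Y^\delta$ is open and closed in $O_j$. Its
boundary thus lies in $\partial O_j$. These sets converge to $Y$, so
$Y\in\cL_{F,D}$. Hence $C\in\Sigma_{F,D}$, and $\Sigma$ is regular.

(b) This follows from Lemmas~\ref{lem:sigma}(a) and~\ref{lem:limits}(a).

(c) The set $\overline P$ is null, and is a limit of sets $O_j\in\cG_{F,D}$.
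Choose null sets $Z_j\supset\partial O_j$ that are controlled in $\cE$ and lie
in a fixed box. A subsequence converges to a controlled set $Z$, which is null
by Lemma~\ref{lem:limits}(d). For large $j$, a given ball centered in $P$
meets both $O_j$ and its complement, and hence meets $Z_j$. So $P\subset Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Theorem~\ref{thm:BNZ}(1) shows that (2) implies (1). Assume (1). Let
$\cW_{F,D}$ consist of the finite unions of images, under surjective linear
maps, of zero sets of $(F,d_j)$-terms, where $\sum d_j\le D$. Sums of squares
give (K2), and (1) gives (K3). Thus $\cW$ is a Khovanskii class, and it
contains the graphs of the $f_i$. Apply Theorem~\ref{thm:sigma}(a), pass to
the reduct generated by the $f_i$, and use Lemma~\ref{lem:regular}.
\end{proof}

\section{Rolle leaves}\label{sec:rolle}

In this section we prove Theorems~\ref{thm:closure} and~\ref{thm:A}. Fix a
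structure $\cS$ with a regular filtration $\Omega$.

Let $\omega$ be a nowhere vanishing $1$-form of class $C^1$ on an open set
$U\subset\R^m$. A \emph{Rolle leaf} of $\omega$ is a $C^1$ hypersurface $L$,
closed in $U$ and with $T_pL=\ker\omega(p)$, such that every $C^1$ path in $U$
with both ends in $L$ is tangent to $\ker\omega$ at some point. We do not
require $L$ to be connected. By uniqueness for ordinary differential
equations, a path that starts in $L$ and is everywhere tangent to $\ker\omega$
stays in $L$; see the proof of \cite[Lemma 1.4]{Spe}.

A \emph{Pfaffian set} of complexity $(F,D)$ is a set
\[
 K=W\cap L_1\cap\dots\cap L_k,\qquad 0\le k\le F,
\]
where $L_i$ is a Rolle leaf of a form $\omega_i\in\Omega_{F,D}$, and
$W\in\Omega_{F,D}$ lies in the domains of all the $\omega_i$. Let $\cW_{F,D}$
consist of the finite unions of coordinate projections of Pfaffian sets of
complexities $(F,D_j)$, where $\sum D_j\le D$. The product of a Rolle leaf
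with $\R$ is a Rolle leaf. It follows that $\cW$ satisfies (K1) and (K2).

\subsection{The Khovanskii bound}
We follow the argument of Khovanskii \cite{Kho}, Moussu--Roche \cite{MR} and
Speissegger \cite[Section 2]{Spe}, keeping track of complexity. The parameters
$x$ will be needed in Section~\ref{sec:count}.

\begin{lemma}\label{lem:cut}
Let $K\subset\R^n\times\R^l$ be as above, where $n\ge0$. There are $O_F(1)$
disjoint $C^1$ manifolds $M\subset W$, controlled in $\Omega$, such that:
\begin{enumerate}
\item on each $M$, the forms $dx_1,\dots,dx_n,\omega_1,\dots,\omega_k$ span
the cotangent spaces, and each subfamily of them has constant rank;
\item for every $x\in\R^n$, every component of $\{x\}\times K_x$ meets some
$M$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $\dim W$, the empty set being trivial. Outside a
controlled subset $W_0$ of smaller dimension, $W$ is a $C^1$ manifold of
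dimension $\dim W$ on which the ranks of all subfamilies are locally constant.
Partition $W\setminus W_0$ into $O_F(1)$ manifolds $M$ according to these
ranks. Let $V_p\subset T_pM$ be the common kernel of all the forms. We keep
those $M$ on which $V_p=0$.

Consider one of the other $M$. Put $\rho(p)=1/\dist(p,\overline M\setminus M)$,
or $\rho=0$ if $M$ is closed, and let $\phi_c(p)=\rho(p)+\|p-c\|^2$. Let $M_c$
be the set of $p\in M$ at which either $\rho|_M$ is not differentiable or
$d\phi_c$ vanishes on $V_p$. For fixed $p$, the latter condition confines $c$
to a proper affine subspace. So we can choose $c$ with $\dim M_c<\dim M$.

The sublevel sets of $\phi_c$ in $M$ are compact. A component of
$M\cap(\{x\}\times K_x)$ is closed in $M$, so $\phi_c$ attains a minimum on
it, say at $p$. Choose a subfamily of the forms that is a basis of their span
on $M$. The corresponding hyperplanes and leaves through $p$ cut $M$
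transversally, in a manifold whose tangent spaces are the $V_q$. Near $p$ this
manifold lies in the remaining hyperplanes and leaves, by the uniqueness
statement above. Hence $p\in M_c$.

Thus a component of $\{x\}\times K_x$ that misses the manifolds we kept must
meet $W_1=W_0\cup\bigcup M_c$. It then contains a component of the fiber of
$K\cap W_1$. Apply the induction hypothesis to $W_1$.
\end{proof}

\begin{proposition}
A Pfaffian set of complexity $(F,D)$ has at most $\poly_F(D)$ components.
Consequently $\cW$ is a Khovanskii class.
\end{proposition}

\begin{proof}
We use induction on $k$. For $k=0$, use Lemma~\ref{lem:regular}. In general,
apply Lemma~\ref{lem:cut} with $n=0$. It suffices to bound $\#(K\cap M)$ for
each $M$, which is immediate if $\dim M=0$. Otherwise choose $J$ such that the
$\omega_i$, $i\in J$, form a basis of the cotangent spaces of $M$, and fix
$j\in J$. The set $M\cap\bigcap_{i\in J\setminus\{j\}}L_i$ is a $C^1$ curve,
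and by induction it has at most $\poly_F(D)$ components. It is nowhere tangent
to $\ker\omega_j$, so each component meets $L_j$ at most once.
\end{proof}

\subsection{Adjoining the leaves}
Write $\cS^+$ for the structure with the filtration $\Omega^+=\Sigma(\cW)$.

\begin{proposition}\label{prop:leaves}
Every set in $\cW_{F,D}$ is controlled in $\Omega^+$.
\end{proposition}

\begin{proof}
It suffices to treat sets of $\Omega_{F,D}$ and single leaves. If
$W\in\Omega_{F,D}$ is compact, then $\partial(W^\eps)$ is compact, null and
controlled in $\Omega$. Hence $W$ is controlled in $\cL$. A controlled cell is
an increasing union of controlled compact sets. Sharp cell decomposition
therefore gives $\Omega\le\Omega^+$.

Let $L$ be a Rolle leaf of $\omega=\sum a_i\,dx_i$ on $U\subset\R^m$. Covering
$U$ by the sets $\{a_i\ne0\}$, we may assume that $a_m$ does not vanish. Then
$L$ is locally a graph over the first $m-1$ coordinates. For $t>0$ and
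$\eps>0$ sufficiently small in terms of $t$, put
\[
 V_t=\{p:\|p\|<1/t,\ \dist(p,\R^m\setminus U)>t\},\qquad
 O_\eps=V_t\cap\bigl((L\cap V_{t/2})+(-\eps,\eps)e_m\bigr).
\]
The set $O_\eps$ is open. Since $L$ is closed in $U$, a point of
$V_t\cap\overline{O_\eps}$ has the form $p+se_m$, with $p\in L\cap V_{t/2}$
and $|s|\le\eps$. Therefore
\[
 \partial O_\eps\subset\partial V_t\cup
 \bigl((L\cap\overline{V_{t/2}})\pm\eps e_m\bigr).
\]
The right side is compact, null and controlled in $\cW$. As $\eps\to0$, the
sets $O_\eps$ converge to a set that is controlled in $\cL$ and lies between
$L\cap V_t$ and $L$. Every finite subset of $L$ lies in some $V_t$, so $L$ is
controlled in $\Omega^+$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:closure}]
If $\Omega$ lacks sharp cell decomposition, enlarge it by
Theorem~\ref{thm:BNZ}(2). It is then regular. Define $\Omega^0=\Omega$,
$\Omega^{i+1}=(\Omega^i)^+$ and
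\[
 \Omega^\infty_{F,D}=\bigcup_{i\le F}\Omega^i_{F,D}.
\]
Since $\Omega^i\le\Omega^{i+1}$, the sets in $\Omega^\infty_{F,D}$ are
controlled in $\Omega^F$. Conversely, a set that is controlled in $\Omega^F$
or $\Omega^{F+1}$ is controlled in $\Omega^\infty$. Hence $\Omega^\infty$ is
regular and satisfies (1). Proposition~\ref{prop:leaves} gives (2), and
Theorem~\ref{thm:sigma}(b) gives (3). By Lemma~\ref{lem:regular} we may
replace $\Omega^\infty$ by an equivalent sharply o-minimal filtration. The
induced filtration on a reduct is sharply o-minimal and regular, so it has
sharp cell decomposition by the same lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The structure $\cS^\infty$ is closed under taking Rolle leaves, so it contains
$\cP(\cS)$. Let $f_1,\dots,f_r$ be a Pfaffian chain, with
$\partial_jf_i=P_{ij}(x,f_1,\dots,f_i)$. By \cite[Example 1.3]{Spe}, the graph
of $f_i$ is a Rolle leaf of
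\[
 dy-\sum_jP_{ij}\bigl(x,f_1(x),\dots,f_{i-1}(x),y\bigr)\,dx_j.
\]
Applying Theorem~\ref{thm:closure}(2) $r$ times gives the stated complexity.
It also shows that $\RPf$ and $\cS(\exp)$ are reducts of $\cS^\infty$.
\end{proof}

\section{Derivatives and point counting}\label{sec:count}

In this section we prove Theorem~\ref{thm:count}, which contains
Theorem~\ref{thm:B}. We keep the notation of Section~\ref{sec:rolle}. The plan
is to approximate functions of $\cS^+$ by solutions of differential equations
over $\cS$, and to pass to the limit. We call a set \emph{$r$-controlled} if
it has complexity $(O_F(1),\poly_F(D,r))$. Derivatives are extended by zero
where they are undefined. Convergence in measure means convergence in measure
on every box.

\subsection{Approximation in measure}

\begin{lemma}\label{lem:measure}
Let $f_j:\R^n\to\R$ be in $\Omega^+_{F,D}$, and suppose that $f_j\to f$ in
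measure, where $f$ is definable in $\cS^+$.
\begin{enumerate}
\item[(a)] $\partial^\alpha f_j\to\partial^\alpha f$ in measure for every
$\alpha$.
\item[(b)] $f$ agrees almost everywhere with a function of complexity
$(O_F(1),\poly_F(D))$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Consider the set where $h_j=f_j-f$ is locally $C^1$, $|h_j|\le\delta$ and
$|\partial_ih_j|\ge\eta$. It meets each line parallel to $e_i$ in at most $N$
intervals, with $N$ independent of $j,\delta,\eta$. Each interval has length
at most $2\delta/\eta$. Letting $j\to\infty$ and then $\delta\to0$ shows that
$\partial_ih_j\to0$ in measure. The functions $\partial_if_j$ have bounded
complexity, so we may iterate.

(b) Let $A_j=\{y<f_j(x)\}$ and $A=\{y<f(x)\}$, and fix an open box
$Q\subset\R^{n+1}$. By Theorem~\ref{thm:sigma}(b) and
Lemma~\ref{lem:limits}(d), a subsequence of the sets $\partial(A_j\cap Q)$
converges to a controlled null set $Z$. Along this subsequence, a closed ball
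in $Q\setminus Z$ is eventually either inside $A_j$ or disjoint from it. By
convergence in measure, the same holds for $A$ up to a null set. So $A\cap Q$
agrees almost everywhere with a union of components of $Q\setminus Z$, and
such a union is controlled.

Let $S$ be the interior of $\overline A$. Definable sets that agree almost
everywhere have closures with the same interior, so $S\cap Q$ is controlled.
Taking the increasing union over $Q$, we see that $S$ is controlled. Finally,
$f(x)=\sup S_x$ almost everywhere.
\end{proof}

\begin{lemma}\label{lem:approx}
Let $f:\R^n\to\R$ be in $\Omega^+_{F,D}$. There are $l=O_F(1)$, maps
$u^j:\R^n\to\R^l$ controlled in $\Omega^+$, and matrix-valued maps $G^j$ on
$\R^{n+l}$ controlled in $\Omega$, such that
\[
 du^j=G^j(x,u^j)\ \text{ almost everywhere},\qquad u^j_1\to f\ \text{ in measure}.
\]
\end{lemma}

\begin{proof}
Fix an open box $Q$ and $\eps>0$. It suffices to find one such pair $(u,G)$
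with $|u_1-f|<2\eps$ on $Q$ outside a set of measure $3\eps$.

Choose $R$ so that $Q_0=\{x\in Q:|f(x)|\le R\}$ has
$\mu(Q\setminus Q_0)<\eps$. By Theorem~\ref{thm:sigma}(c), the graph of
$f|_{Q_0}$ lies in a null set $Z=\lim A_j$, with $A_j$ controlled in $\cW$. In
particular $\mu(A_j)\to0$. The sets
\[
 T_j=\{x\in Q:\dist(f(x),(A_j)_x)<\eps\}
\]
are controlled in $\Omega^+$, and we may assume that they converge. The limit
contains every point of $Q_0$ at which $f$ is continuous. Hence
$\mu(Q_0\setminus T_j)\to0$, by Lemmas~\ref{lem:limits}(d)
and~\ref{lem:sigma}(a). Fix a large $j$. For $x\in Q$ outside a set of measure
$3\eps$, we then have $x\in T_j$ and $\mu((A_j)_x)<\eps$. Call these $x$
\emph{good}.

Write $A_j$ as the union of the projections to $\R^{n+1}$ of controlled
Pfaffian sets $K_\nu\subset\R^n\times\R^{l-1}$, where
$1\le\nu\le\poly_F(D)$. Let $K_\nu'$ be the part of $K_\nu$ lying in the
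manifolds $M$ of Lemma~\ref{lem:cut}. If $x$ is good, then some $(K_\nu)_x$
contains a point $v$ with $|v_1-f(x)|<\eps$. On the component of that point,
the first coordinate ranges over an interval in $(A_j)_x$, of length less than
$\eps$. So $(K'_\nu)_x$ contains a point $v$ with $|v_1-f(x)|<2\eps$. By
controlled definable choice, let $u(x)=(v,\nu)$ be such a pair whenever one
exists, and let $u(x)=0$ otherwise.

For $p$ in one of the manifolds $M$ attached to $K_\nu$, the space
$T_pM\cap\bigcap_i\ker\omega_i(p)$ projects injectively to $\R^n$. Where it
projects onto $\R^n$, it is the graph of a linear map $G_\nu(p)$. Put
$G(p,\nu)=(G_\nu(p),0)$ at these points, and $G=0$ elsewhere. This map is
controlled in $\Omega$. Near almost every $x$, either $u=0$, or $\nu$ is
constant and $v$ is a $C^1$ map with graph in a single $K_\nu\cap M$. In both
cases $du=G(x,u)$.
\end{proof}

\subsection{Lie derivatives}
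The graph of $u^j$ is a null set. We therefore need to know Lie derivatives
along all trajectories, and not just almost everywhere.

\begin{lemma}\label{lem:trajectory}
Suppose that $\Omega$ has sharp Lie derivatives. Let $g,\xi\in\Omega_{F,D}$ be
a function and a vector field on $\R^m$, and let $r\ge1$. There is an
$r$-controlled function $H$ such that, for every $C^1$ path with
$\gamma'=\xi(\gamma)$, we have $(g\circ\gamma)^{(r)}=H\circ\gamma$ on a dense
open set of times.
\end{lemma}

\begin{proof}
We partition $\R^m$ into finitely many locally closed sets, and define $H$ on
each so that the identity holds for trajectories contained in it. This
suffices: the preimages of these sets under $\gamma$ are locally closed, so
the union of their interiors is dense.

Decompose the $r$-controlled set that remains to be treated, initially $\R^m$,
into cells. On points put $H=0$. Any other cell is mapped homeomorphically onto
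an open set $C$ by a coordinate projection $\pi$. On $C$ put
$h_0=g\circ\pi^{-1}$ and $\zeta=\pi\circ\xi\circ\pi^{-1}$. Choose
$r$-controlled functions $h_1,\dots,h_r$ with $h_i=\zeta^ih_0$ almost
everywhere. Let $C'$ be the interior of the subset of $C$ where, for every
$i<r$, the function $h_i$ is differentiable and $\zeta h_i=h_{i+1}$. Then $C'$
is $r$-controlled and dense in $C$. By the chain rule, $H=h_r\circ\pi$ works
on the part of the cell over $C'$. The set that remains is $r$-controlled and
has smaller dimension, so the process ends after at most $m+1$ rounds.
\end{proof}

\begin{proposition}\label{prop:lie}
If $\Omega$ has sharp Lie derivatives, then so does $\Omega^+$.
\end{proposition}

\begin{proof}
Let $g,\xi\in\Omega^+_{F,D}$. Apply Lemma~\ref{lem:approx} to
$g,\xi_1,\dots,\xi_n$ and concatenate the results. After renumbering the
coordinates, we obtain solutions of $du^j=G^j(x,u^j)$ such that
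$g^j=u^j_0\to g$ and $\xi^j=(u^j_1,\dots,u^j_n)\to\xi$ in measure. Write
$v'=(v_1,\dots,v_n)$. Apply Lemma~\ref{lem:trajectory} to the function $v_0$
and the vector field
\[
 \Xi^j(x,v)=\bigl(v',\,G^j(x,v)v'\bigr),
\]
and call the resulting function $H^j$.

On a dense open definable set, $u^j$ is a $C^r$ solution of its equation and
$H^j(x,u^j(x))$ is continuous. There, the map $x\mapsto(x,u^j(x))$ takes
trajectories of $\xi^j$ to trajectories of $\Xi^j$. Hence
\[
 (\xi^j)^rg^j=H^j(x,u^j(x))\quad\text{almost everywhere}.
\]
The right side is $r$-controlled, uniformly in $j$. The left side is a fixed
polynomial in the derivatives of $g^j$ and $\xi^j$, so it tends to $\xi^rg$ in
measure by Lemma~\ref{lem:measure}(a). Now apply Lemma~\ref{lem:measure}(b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
By Proposition~\ref{prop:lie}, each $\Omega^i$ has sharp Lie derivatives, and
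hence so does $\Omega^\infty$.

Let $f:\R^n\to\R$ be in $\Omega^\infty_{F,D}$. Use the fields
$\partial_1,\dots,\partial_n$ in turn. For $0<|\alpha|\le r$ this gives
$r$-controlled functions $h_\alpha$ equal to $\partial^\alpha f$ almost
everywhere. Replace $h_\alpha(x)$ by the limit of $h_\alpha(x')$ as $x'\to x$
through points of continuity of $h_\alpha$, wherever this limit exists. Then
$h_\alpha=\partial^\alpha f$ on the whole open set where $f$ is $C^r$. Put
$h_0=f$. That open set is the interior of the set where all the $h_\alpha$ are
continuous and $\partial_ih_\alpha=h_{\alpha+e_i}$ for all $i$ and
$|\alpha|<r$. It is therefore $r$-controlled. This proves sharp derivatives,
and Theorem~\ref{thm:BNZ}(4) gives \eqref{eq:wilkie}.

Finally, filter $\Ralg$ by the number of variables and the sum of the degrees
of the polynomials in a quantifier-free description. This filtration is
regular, by cylindrical algebraic decomposition \cite[Chapter 11]{BPR}. Each
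coordinate $u_i$ of $u=(g,\xi)$ satisfies an equation $P_i(x,u_i)=0$, where
$P_i(x,y)$ is squarefree of degree $\poly_F(D)$. The product
$q=\prod_i\partial_yP_i(x,u_i)$ is nonzero for almost every $x$. Implicit
differentiation and induction on $r$ give $\xi^rg=N_r(x,u)/q^{2r}$ almost
everywhere, where $N_r$ is a polynomial of degree at most $r\poly_F(D)$. So
$\Ralg$ has sharp Lie derivatives.
\end{proof}

\section{A counterexample}\label{sec:example}

In this section we prove Theorem~\ref{thm:C}. We construct piecewise
polynomial functions with many pieces, of which a system in few variables can
detect only a few. A solution of a system is \emph{nondegenerate} if the
Jacobian is invertible there.

\begin{proposition}\label{prop:spline}
There are constants $c_1,c_2,\dots$ with the following property. For each
integer $A\ge1$ and all sufficiently large $D$, there is a $C^2$ function
$f:\R\to\R$ such that:
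\begin{enumerate}
\item $\R$ is covered by at most $12D^A$ closed intervals, on each of which
$f$ is a polynomial of degree at most $D$;
\item the graph of $e^x+f(x)$ contains $D^A$ rational points of height at most
$e^{D^2}$;
\item for all $k\ge1$ and $d\ge D$, and every polynomial map
$P:\R^{3k}\to\R^k$ of degree at most $d$, the system
\[
 P\bigl(x_1,f(x_1),f'(x_1),\dots,x_k,f(x_k),f'(x_k)\bigr)=0
\]
has at most $d^{c_k}$ nondegenerate solutions.
\end{enumerate}
\end{proposition}

The essential point is that $c_k$ does not depend on $A$.

\subsection{The construction}
Throughout, $D$ is large in terms of $A$. Put
\[
 s=3A,\qquad R=2^D,\qquad \eta=R^{-1}(DR)^{-s}.
\]
Fix a $C^s$ function $\chi$ that vanishes outside $(0,1)$, equals $1$ on
$[\frac14,\frac34]$, and is a polynomial of degree $2s+1$ on each of the two
remaining intervals.

Consider the full $D$-ary tree of depth $A$. It has at most $2D^A$ nodes.
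Write $|v|$ for the depth of $v$; ancestors and descendants are always proper.
We attach to each node an interval $J_v$, with an increasing affine coordinate
$z_v:J_v\to[0,1)$. At the root $J_v=[0,1)$. At each inner node choose,
uniformly and independently, a number
$a_v\in(\frac14,\frac12]\cap R^{-1}\Z$ and a polynomial $p_v$ of degree less
than $s$ with coefficients in $(0,1]\cap R^{-1}\Z$. Divide
\[
 I_v=\{a_v\le z_v<a_v+1/R\}
\]
into $D$ equal intervals, and attach these to the children of $v$. Define
\[
 f=\sum_v\eta^{|v|}\chi(z_v)\,p_v(z_v).
\]
At a leaf $v$, we take for $p_v$ the constant in $[0,1)$ for which
$e^x+f(x)\in\eta^A\Z$ at the midpoint of $J_v$. This gives $D^A$ rational
points of logarithmic height at most $O_A(1)D$, which proves (2).

Define the \emph{zone} $Z_v$ to be $\R\setminus I_v$ at the root, $J_v$ at a
leaf, and $J_v\setminus I_v$ otherwise. The zones partition $\R$. The closure
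of each is a union of at most six intervals of positive length on which $f$ is
a polynomial of degree at most $3s$. This proves (1). The zone $Z_v$, its
intervals and its polynomials depend only on the choices at $v$ and at its
ancestors.

By B\'ezout's theorem, a product of $k$ zones contains at most $(6d^2)^k$
nondegenerate solutions. If $k>A$ or $d>D^A$, there are at most $2d^k$ zones,
and (3) follows. From now on we assume that $k\le A$ and $D\le d\le D^A$.

\subsection{Counting solutions}
A tuple of nodes $\tau=(v_1,\dots,v_k)$ is \emph{occupied}, for a given $P$,
if $Z_{v_1}\times\dots\times Z_{v_k}$ contains a nondegenerate solution. A
\emph{pivot} of $\tau$ is an ancestor of an entry of $\tau$ that is not itself
an entry.

\begin{lemma}\label{lem:pivot}
Fix $P$, a tuple $\tau$ with a pivot $u$, and the random choices at all nodes
other than $u$. Then $\tau$ is occupied with probability at most $R^{-1/2}$.
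\end{lemma}

\begin{proof}
Let $\Lambda$ be the set of $i$ for which $v_i$ is a descendant of $u$, and
fix $i_0\in\Lambda$. For $i\notin\Lambda$, the polynomials of $Z_{v_i}$ do not
depend on the choice at $u$. Near $I_u$ we have
\[
 f=q+\eta^{|u|}\,(p_u+w)(z_u),
\]
where $q$ is a fixed polynomial and $w$ comes from the descendants of $u$.
Nodes of the same depth contribute functions with disjoint supports, apart
from endpoints. So the derivatives of $w$ of orders $0,\dots,s$ are bounded by
$O_A(1)\sum_{j\ge1}\eta^j(DR)^{js}=O_A(1)/R$.

Let $h\in\R^s$ be a polynomial of degree less than $s$. In the system $P$,
replace $f$ by $q+\eta^{|u|}h(z_u)$ in the variables $x_i$ with $i\in\Lambda$,
and by one of the polynomials of $Z_{v_i}$ in each other variable. This gives
at most $6^k$ polynomial systems. Let $V\subset\R^{s+1}$ consist of the pairs
$(h,z_u(x_{i_0}))$, where $x$ is a nondegenerate solution of one of them. The
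set $V$ does not depend on the choice at $u$. It is semialgebraic, of
complexity $(O_A(1),\poly_A(D))$. Its fibers over $h$ are finite, so
$\overline V$ is null.

Suppose that $x$ occupies $\tau$. Let $h$ be the Hermite interpolant of
$p_u+w$ at the points $z_u(x_i)$, $i\in\Lambda$, with multiplicities at least
three and of total $s$. This is possible because $3k\le s$. By Newton's
interpolation formula, the coefficients of $h-p_u$ are $O_A(1)/R$. The
equations and their Jacobian at $x$ involve only the values of $f,f',f''$ at
the $x_i$. Hence $(h,z_u(x_{i_0}))\in V$, and $(p_u,a_u)$ is within $O_A(1)/R$
of $V$.

The pair $(p_u,a_u)$ is uniformly distributed on $R^{s+1}/4$ points of a grid
of mesh $1/R$. Apply Lemma~\ref{lem:limits}(c), for the class of semialgebraic
sets, to $\overline V\cap[-2,2]^{s+1}$. It bounds the probability by
$\poly_A(D)/R\le R^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:spline}(3)]
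Fix $k$ and $d$. We first reduce to finitely many systems. The maps $P$ form a
space $\R^M$ with $M\le d^{O_k(1)}$. Fix a tuple $\tau$ and an outcome of the
choices at its entries and their ancestors. The set of $P$ for which $\tau$ is
occupied is then defined by an existential formula with $k$ quantified
variables and $O_k(1)$ polynomials of degree $d^{O_k(1)}$. Quantifier
elimination \cite[Theorem 14.16]{BPR} describes this set by the signs of at
most $d^{O_k(1)M}$ polynomials of degree $d^{O_k(1)}$. As the tuple and the
outcome vary, there are at most $R^{O_A(1)}\le R^d$ such formulas.

Any $m$ polynomials of degree at most $\delta$ on $\R^M$ realize at most
$(O(1)m\delta)^M$ sign conditions \cite[Chapter 7]{BPR}. So the systems fall
into at most $R^{d^b}$ classes, where $b$ depends only on $k$, such that
systems in one class have the same occupied tuples for every outcome.

A \emph{chain} of length $T$ is a sequence
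$(\tau_1,u_1),\dots,(\tau_T,u_T)$, where $u_j$ is a pivot of $\tau_j$ and is
neither an entry nor an ancestor of an entry of $\tau_1,\dots,\tau_{j-1}$.
Whether these earlier tuples are occupied does not depend on the choice at
$u_j$. By Lemma~\ref{lem:pivot}, for fixed $P$, all tuples of a given chain
are occupied with probability at most $R^{-T/2}$. There are at most
$(2D^A)^{(k+1)T}\le R^{T/4}$ chains. Take $T=8d^b$. The probability that some
system has a chain of $T$ occupied tuples is at most
\[
 R^{d^b}R^{T/4}R^{-T/2}\le R^{-1}.
\]
There are at most $AD^A<R$ pairs $(k,d)$. We can therefore fix an outcome for
which no such chain exists, for any of these pairs.

Given $P$, take a maximal chain of occupied tuples. Let $\cT$ consist of the
root, the entries of these tuples and their ancestors. Then
$\#\cT\le k(A+1)T$. By maximality, every pivot of every occupied tuple lies in
$\cT$. If an entry of an occupied tuple has depth at least $k$, then one of
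its $k$ nearest ancestors is a pivot, because there are only $k-1$ other
entries. So every entry is at most $k$ levels below a node of $\cT$. Since
$A+1\le D\le d$, there are at most $2D^k\#\cT\le d^{O_k(1)}$ such nodes. The
B\'ezout bound on each product of zones finishes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:C}}
For $A=1,2,\dots$, choose $D_A$ and $f_A$ by Proposition~\ref{prop:spline},
with $D_{A+1}\ge12D_A^A$. Assign to $f_A$ the pair $(1,D_A)$. We verify
condition (1) of Theorem~\ref{thm:criterion}.

Consider an $(F,D)$-term. If it is a polynomial, the bound is classical.
Otherwise let $A$ be the largest index that occurs in it, so that $D_A\le D$.
Each $f_B$ with $B<A$ has at most $D$ polynomial pieces, of degree at most
$D$. Split according to these pieces, write each inequality $x\ge a$ as
$x=a+y^2$ and each $x\le a$ as $x=a-y^2$, and sum the squares of the
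equations. The zero set of the term becomes a union of at most $D^F$
projections of zero sets of functions
\[
 \psi(x)=P\bigl(x_1,f_A(x_1),\dots,x_k,f_A(x_k)\bigr),
 \qquad k\le3F,\quad \deg P\le4D^2.
\]

We count components by the usual critical point argument. Let $Y_1,\dots,Y_m$
be the components of the semialgebraic set $\{\psi=0\}$, and choose
$y_i\in Y_i$. Let $U$ be a closed ball about $0$ of radius greater than
$2+\max\|y_i\|$. Choose disjoint compact neighborhoods $N_i$ of $Y_i\cap U$ in
$U$. For large $\lambda$ and all $c$ with $\|c\|\le1$, the function
$\Phi=\lambda\psi^2+\|x-c\|^2$ exceeds $\Phi(y_i)$ on $\partial N_i$. So
$\Phi$ has at least $m$ critical points. By Sard's theorem, we can choose $c$
so that they are all nondegenerate. Proposition~\ref{prop:spline}(3), applied
to $\nabla\Phi=0$, gives $m\le(8D^2)^{c_k}$.

Theorems~\ref{thm:criterion} and~\ref{thm:closure} now give a sharply
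o-minimal filtration, with sharp cell decomposition, on the structure
generated by $\exp$ and the $f_A$. This structure is $\R_{\exp}$, because the
$f_A$ are semialgebraic. The graph $X_A$ of $e^x+f_A(x)$ has format $O(1)$ and
degree $D_A^{O(1)}$, uniformly in $A$. It contains no semialgebraic arc, since
$e^x$ is not algebraic on any interval. Therefore
\[
 \#X_A^{\mathrm{trans}}\bigl(1,e^{D_A^2}\bigr)\ge D_A^A.
\]
The bound \eqref{eq:wilkie} would give $D_A^{O(1)}$, which is a contradiction
for large $A$. \qed

\end{document}
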